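\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{keytheorem}{Theorem}
\newtheorem{keycorollary}[keytheorem]{Corollary}
\renewcommand{\thekeytheorem}{\Alph{keytheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{keyremark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
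\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Wall crossing and monodromy for non-abelian quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a product of general linear groups, and let $V$ be a representation with trivial determinant which admits a generic stability condition. We construct a local system of categories on the stringy K\"ahler moduli space of $[V/G]$. Its fibre at each generic large radius limit is the derived category of the corresponding GIT quotient, and it extends over conifold points by spherical pairs. No symmetry of the weights is assumed. As a consequence, the fundamental group of the K\"ahler moduli space acts on the derived category of a Calabi--Yau complete intersection in a product of Grassmannians.
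\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Donovan \cite{Don1} showed that the derived equivalences attached to a balanced wall crossing for a torus action form a spherical pair, that is, a perverse schober on a disk \cite{KS}. He suggested viewing this disk as a piece of the complexified space of GIT parameters. Behind the suggestion lies a global conjecture from mirror symmetry and gauge theory \cite{HHP,HR}. For a Calabi--Yau representation, the derived categories of the GIT quotients should be fibres of one local system on the complement of a discriminant, with monodromy at large radius given by line bundles. We call this the monodromy conjecture. Once there are two parameters the discriminant is usually singular, and the conjecture predicts many relations among derived equivalences.

Theorem~\ref{thmA} constructs this local system for arbitrary Calabi--Yau representations of products of general linear groups, provided a generic stability condition exists. Section~\ref{sec simple} illustrates the construction, and Section~\ref{sec examples} applies it to compact Calabi--Yau varieties.

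\subsection{Discussion}

\subsubsection*{Windows from critical values}
We add a quadratic term to the mirror potential of $[V/G]$. The resulting function has infinitely many critical values, and we show that they index a semiorthogonal decomposition of the derived category. The component at the critical value $0$ plays the role of a window. It is mutated when another critical value crosses the positive real axis, and these mutations define the local system.

\subsubsection*{From the torus to $G$}
The difficulty is to prove that the decomposition is single-valued, which amounts to a list of braid relations. For a toric Fano variety such relations follow from homological mirror symmetry. We connect a suitable toric variety to a category of Verma modules for $G$, using twisted differential operators on the flag variety. The toric variety sits at infinite twist, so each relation holds for large twists. We need the relations at twist zero, and semicontinuity goes the wrong way.

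The remedy is topological. The relations that we need lie in a finitely generated \emph{normal} subgroup of a fundamental group, and a change of twist is itself the monodromy along a loop. Conjugating by that loop carries the relations from large twist to twist zero (Theorem~\ref{thm relations}).

\subsubsection*{Two limits}
Letting the toric variety grow, we obtain decompositions for a graded version of $[V/G]$ (Section~\ref{sec descent}). A second limit removes the grading and produces the windows (Section~\ref{sec windows}).

\subsection{Results}
We work over $\C$ and write $\D$ for the bounded derived category of coherent sheaves. Let $G=\prod_a \mathrm{GL}_{k_a}$. Its diagonal torus has Lie algebra $\ft$, character lattice $M=\Z e_1\oplus\dots\oplus\Z e_r$ and Weyl group $W$. A \emph{block} is the set of indices belonging to one factor of $G$. A vector is \emph{regular} if its entries in each block are distinct, and \emph{central} if it is $W$-invariant.

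Let $V$ be a representation whose weights $Q_1,\dots,Q_n$ span $M_\R$ and sum to zero, and put $\fX=[V/G]$. A character $\theta\in M^W$ is \emph{generic} if it lies in no cone spanned by fewer than $r$ weights. The GIT quotient $X_\theta\subset\fX$ is then a smooth Deligne--Mumford stack. The K\"ahler parameters are
\[ t\in\fz=M^W\otimes\C,\qquad q=e^t\in\bT=M^W\otimes\C^*. \]
For $x\in\ft$ put $\kappa_i(x)=\prod_j(1+\langle Q_j,x\rangle)^{Q_{ji}}$, where no factor is allowed to vanish.

\begin{definition}\label{def disc}
The \emph{discriminant} $\Delta\subset\bT$ consists of the points $q$ for which there is a sequence of regular $x\in\ft$ with $|x|\to\infty$ and $\kappa(x)\to q$, such that
\[ |x|\,\frac{\kappa_i(x)-\kappa_{i'}(x)}{x_i-x_{i'}}\longrightarrow 0 \]
whenever $i\neq i'$ lie in one block. The \emph{K\"ahler moduli space} is $\bT-\Delta$.
\end{definition}

Thus $\Delta$ is the closed set where regular solutions of the Coulomb branch equations escape to infinity. When $G$ is a torus it is contained in the zero set of the principal $A$-determinant. In general it is contained in the corresponding set for the diagonal torus, and the last condition discards spurious components (Example~\ref{ex rodland}).

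\begin{keytheorem}\label{thmA}
Assume that a generic character exists. For $t$ in a dense subset of $\fz$ there is a semiorthogonal decomposition
\[ \D(\fX)=\langle\, \cG^+_t,\ \cW_t,\ \cG^-_t\,\rangle \]
with the following properties.
\begin{enumerate}
\item Replacing $t$ by $t+2\pi i\chi$, for $\chi\in M^W$, tensors the decomposition by $\cO(\chi)$.
\item \emph{(Theorem~\ref{thm local system})} Near each point lying over $\bT-\Delta$, the projection functors $\cW_t\to\cW_{t'}$ are equivalences, compatible with composition. They define a $\C[V]^G$-linear action of the fundamental groupoid of $\bT-\Delta$.
\item \emph{(Theorem~\ref{thm large radius})} Let $\theta$ be any generic character. If $|\re t+R\theta|\le1$ with $R\gg0$, then restriction is an equivalence $\cW_t\to\D(X_\theta)$. In this region the loop from $t$ to $t+2\pi i\chi$ acts by $-\otimes\cO(-\chi)$.
\item \emph{(Proposition~\ref{prop spherical})} At a conifold point, the two half-monodromies come from a spherical pair.
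\end{enumerate}
\end{keytheorem}

\begin{keycorollary}\label{corB}
Let $S$ be the zero locus of a regular section of a vector bundle $E$ on $\prod_a\mathrm{Gr}(k_a,n_a)$, where $E$ is associated to a polynomial representation of the tautological quotient bundles and $\det E$ is anticanonical. Define $\Delta$ using $V=\bigoplus_a\Hom(\C^{n_a},\C^{k_a})\oplus E^\vee$. Then $\pi_1(\bT-\Delta)$ acts on $\D(S)$, and loops at large radius act by the corresponding line bundles.
\end{keycorollary}

\begin{keyremark}
Actions are understood up to isomorphism of functors. We do not extend the local system over the deeper strata of $\Delta$. Nor do we identify $\cW_t$ with a window given by an explicit grade restriction rule, such as those of \cite{HL,BFK,EHKR}.
\end{keyremark}

\subsection{Earlier work}
For quasi-symmetric representations the discriminant is a union of translated subtori. Halpern-Leistner and Sam \cite{HLS} proved the conjecture in that case, and \v{S}penko and Van den Bergh \cite{SVdB} extended the local system to a perverse schober. Further toric cases are due to Kite \cite{Kite}. Barbieri, Hanlon and Hicks \cite{BHH} treat toric surfaces, and record that the general conjecture is open even for tori.

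For non-abelian groups without quasi-symmetry, the Pfaffian--Grassmannian model is treated in \cite{ADS,Don2}. Eager, Hori, Knapp and Romo \cite{EHKR} study it and other one-parameter models through the hemisphere partition function; see also \cite{LR}. Bu, P\u{a}durariu and Toda \cite{BPT} construct semiorthogonal decompositions of general stacks by different means.

Several of our tools are borrowed. Flag varieties are used to abelianize wall crossings by Thaddeus \cite{Tha}. Categorical Stokes structures appear in \cite{SS,KSS}. The normal subgroup argument is in the tradition of Zariski and Nori \cite{Nori}. The link between periodic mutations and spherical functors is due to Halpern-Leistner and Shipman \cite{HLSh}. The main outside input is mirror symmetry for toric Fano manifolds, stated as Theorem~\ref{thm toric}.

\section{Simple cases}\label{sec simple}

\subsection{Example: one wall}
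Let $G=\C^*$ with nonzero weights, and put $e^{t_*}=\prod_jQ_j^{Q_j}$. Up to a positive constant, the critical values that index our decomposition are
\[ 0\qquad\text{and}\qquad (t-t_*-2\pi ik)^2,\quad k\in\Z . \]
None of the latter is real and positive unless $\im(t-t_*)\in2\pi\Z$. So $\cW_t$ is constant on each horizontal strip between these lines, and it restricts to an equivalence on both GIT quotients. When $t$ circles $t_*$, one value circles $0$ twice. The resulting four mutations return to the starting point and give a spherical pair, of the same shape as the one in \cite{Don1}.

\subsection{Example: a relation that does not specialize}
For $G=\mathrm{GL}_2$, the smallest instance of the degeneration in Section~\ref{sec relations} takes $\bP^1\times\bP^1$ to the Hirzebruch surface $\mathbb F_2$. The line bundles $\cO(1,0)$ and $\cO(0,1)$ are orthogonal on the first surface but not on the second. Their critical values meet along the divisor $q_1=q_2$, which is fixed by the Weyl reflection. Theorem~\ref{thm relations} says that, after quantization, relations can fail only along divisors of this kind.

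\section{Background}

\subsection{Stokes structures}
A \emph{spectrum} over a convex set $U$ in a complex vector space is an analytic hypersurface $\Sigma\subset U\times\C$ such that, for each $K$, the part where $\re u\ge -K$ is proper over $U$ with finite fibres. The points $u\in\Sigma_t$ are called \emph{values}. The \emph{height} of a value is $\im u$ and its \emph{depth} is $-\re u$.

A \emph{half-strip} is a set $[x,\infty)+i[y,y']$. A \emph{region} is the image of a half-strip under a compactly supported homeomorphism of $\C$. A horizontal cut of the half-strip divides the region $\Omega$ into an upper part $\Omega^+$ and a lower part $\Omega^-$.

\begin{definition}\label{def stokes}
A \emph{Stokes structure} in a triangulated category assigns a thick subcategory $\cF(t,\Omega)$ to each $t$ and each region whose boundary misses $\Sigma_t$. It must be locally constant in $(t,\Omega)$, vanish if $\Omega$ contains no value, and satisfy
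\begin{equation}\label{eq cut}
\cF(t,\Omega)=\langle\cF(t,\Omega^+),\cF(t,\Omega^-)\rangle
\end{equation}
for each cut that misses $\Sigma_t$.
\end{definition}

So there are no morphisms from lower to upper regions. We write $\cF(t,K)$ for the category of a half-strip containing exactly the values of depth less than $K$.

A thin neighbourhood of a vanishing path from a value to $+\infty$ is a region. A distinguished system of paths therefore gives a semiorthogonal decomposition, and braids act by mutation. If the category of a path is generated by an exceptional object, we call that object a \emph{thimble}. Exceptional objects are always taken up to shift.

Conversely, let $\Sigma$ be finite over an open convex set $U$, and let $\Xi\subset U$ be the locus where values collide. An exceptional collection attached to a distinguished system at one point extends to a Stokes structure exactly when $\pi_1(U-\Xi)$ fixes it. If $\Sigma$ extends to the closure of $U$, then so does the structure.

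\begin{lemma}\label{lem continuation}
Let $t_s$ be a path and $\Omega_s$ a continuous family of regions, for $0\le s\le1$. Suppose that each value meeting $\partial\Omega_s$ is moving strictly inwards.
\begin{enumerate}
\item We have $\cF(t_0,\Omega_0)\subset\cF(t_1,\Omega_1)$.
\item Suppose that values in $\Omega_s$ never merge or split. Take a chain of subregions of $\Omega_1$ that adds the values one at a time. Then the category of any subregion of $\Omega_0$ is obtained from the categories of the chain in finitely many steps, depending only on $\Sigma$. Each step recovers one term of \eqref{eq cut} from the other two.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), enlarge the region slightly at each time when a value enters. For (2), the chain gives a distinguished system in $\Omega_1$. Any other system differs from it by a braid, and a mutation is a composite of such steps. Finally, a subregion of $\Omega_0$ is carried by an isotopy to a subregion of $\Omega_1$.
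\end{proof}

The next lemma turns local orthogonality into global orthogonality.

\begin{lemma}\label{lem orthogonal}
Let $\Sigma'$ and $\Sigma''$ be finite spectra over the closed unit disk, and let $d>0$. Suppose that both fibres at $z=0$ lie in $|u|<d/4$, and that the two fibres are at distance greater than $d$ when $|z|=1$. Take thimbles for $\Sigma'\cup\Sigma''$ at a generic point, and continue them along all paths, possibly in a multivalued way. Suppose that, near each point of $\Sigma'\cap\Sigma''$ and for each continuation, the local thimbles of $\Sigma'$ are orthogonal to those of $\Sigma''$. Then the category generated by the thimbles is an orthogonal sum $\cA'\oplus\cA''$, where $\cA'$ contains all thimbles of $\Sigma'$ and $\cA''$ all those of $\Sigma''$.
\end{lemma}

Here the local thimbles are those of the colliding values, along paths that are parallel outside a small disk.

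\begin{proof}
Replace $\Sigma'$ by its translate $\Sigma'+\eta$, for $|\eta|\le d$. The hypothesis persists for small $\eta$. Indeed, near each old intersection the local category is an orthogonal sum, so all mutations there take place within the two summands and do not depend on $\eta$.

Shrink the disk slightly, so that no values collide for $|z|=1$. The collision locus in $(z,\eta)$-space is then finite over the $\eta$-disk. Its complement is a fibre bundle away from finitely many $\eta$, and $z=1$ is a section over the whole $\eta$-disk. So the hypothesis holds for every generic $\eta$ and every continuation.

Fix a generic $z$ near $0$. The circle $|\eta|=d$ is a product of loops around collisions, and each of these acts trivially. This circle takes the cluster $\Sigma'+\eta$ once around the cluster $\Sigma''$. Hence the decomposition $\langle\cA',\cA''\rangle$ defined by the clusters is fixed by a double mutation. This means that the left and right orthogonals of $\cA'$ agree, so the decomposition is orthogonal. Further mutations stay within the summands.
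\end{proof}

\subsection{Toric mirror symmetry}
Let $Y$ be a smooth toric Fano variety with Picard group $\hat M$, and let $w$ run through the classes of its toric divisors, with repetition. For $t\in\hat M_\C$ the mirror is the function $\sum y_w$ on the torus $\prod y_w^{\,w}=e^t$. Its critical points are given by $y_w=\langle w,\hat\sigma\rangle$ for some $\hat\sigma\in\hat M_\C^\vee$, and the critical values satisfy
\[ u=\langle c_1(Y),\hat\sigma\rangle,\qquad du=\langle dt,\hat\sigma\rangle. \]
Translating $t$ by $\lambda c_1(Y)$ multiplies $\hat\sigma$ and $u$ by $e^\lambda$. The Laurent polynomial is convenient and nondegenerate for every $t$, because the proper faces of its Newton polytope are simplices. So the critical values form a finite spectrum. The Fukaya--Seidel categories form a local system on $\hat M\otimes\C^*$, in which Lefschetz thimbles vary by mutation \cite{Sei}.

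\begin{theorem}[\cite{FZ,Iri}]\label{thm toric}
The derived Fukaya--Seidel category is equivalent to $\D(Y)$, and a distinguished system of thimbles is a full exceptional collection. Under this equivalence, monodromy along $\chi\in\hat M$ acts on $K_0(Y)$ as tensoring by $\cO(\pm\chi)$, with a sign independent of $\chi$.
\end{theorem}

Fang and Zhou \cite{FZ} deduce the equivalence from \cite{GPS,Kuw}, and show that it induces Iritani's identification of $K_0(Y)$ with relative homology; see also \cite{Wue}. The monodromy of that lattice is computed in \cite{Iri}. After dualizing if necessary, we obtain a Stokes structure in $\D(Y)$ ordered as in \eqref{eq cut}.

By \cite{BO}, each monodromy functor is a shift of a line bundle twist composed with an automorphism. The automorphism acts trivially on $\hat M$, so it lies in the identity component \cite{Cox} and fixes all exceptional objects. Thus translation by $2\pi i\chi$ tensors the Stokes structure by $\cO(\pm\chi)$.

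\section{Braid relations}\label{sec relations}

\subsection{Two towers}
Put $\tilde G=G\times\C^*$, with character lattice $\tilde M=M\oplus\Z e_0$. Let $\tilde V=V\oplus\C$, scaled by the new factor. Its weights are $\tilde Q_j=Q_j+e_0$ for $0\le j\le n$, where $Q_0=0$. Write $\tilde\fX=[\tilde V/\tilde G]$.

Fix an integer $c$, large in terms of $V$. Let $N$ be a large prime, and put $N_0=\lfloor N/c\rfloor$. Let $\hat G=\tilde G\times\C^*$, with lattice $\hat M=\tilde M\oplus\Z e_\infty$ and basis
\[ f_i=e_i+e_\infty\quad(0\le i\le r),\qquad f_\infty=e_\infty. \]
Let $\hat V$ be the sum of $\tilde V$ and the representation in which $f_0$ occurs $N_0$ times and each of $f_1,\dots,f_r,f_\infty$ occurs $N$ times. So we add $N$ vectors for each block.

There are $m=N_0+n+1$ weights of $\hat V$ that involve $f_0$. Write them as $f_0+g_l$, so that $g=\sum g_l=-(n+1)f_\infty$. The weights of $\hat V$ define a toric $\bP^{m-1}$-bundle $Y$ over $(\bP^{N-1})^{r+1}$. It is Fano, because $c_1(Y)-m(f_0+g_l)$ is ample on the base for every $l$ when $c$ is large.

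Let $\Fl$ be the flag variety of $G$. Let $\tilde{\mathfrak g}$ be the space of pairs of a flag $F_\bullet$ and an endomorphism $\xi$ preserving it, with eigenvalues $z=(z_1,\dots,z_r)$. Define the open substack
\[ Z\subset[(\hat V\times\tilde{\mathfrak g})/\hat G] \]
by three conditions. In each block, the $N$ vectors generate $\C^k$ over $\C[\xi]$. The coordinates of weight $f_\infty$ are not all zero. The $m$ coordinates of weights $f_0+g_l$ are not all zero.

For regular $z$ the fibre $Z_z$ is $Y$, with the same line bundles $\cO(\chi)$. Moreover $Z$ is a tower of projective bundles over $z$-space. To see this in one block, let $K_i$ be the kernel of $\C[x]^N\to\C^k/F_i$. Choosing $K_{i-1}\subset K_i$ means choosing a quotient line $\cO(f_i)$ of the rank $N$ bundle $\cE_i=K_i/(x-z_i)K_i$. There is a triangle
\begin{equation}\label{eq quot}
\cE_i\longrightarrow\cO^N\longrightarrow\operatorname{Cone}\big(\xi-z_i\text{ on }\C^k/F_i\big),
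\end{equation}
so $\det\cE_i$ is trivial. From the top down, the stages of the tower are labelled $0,1,\dots,r,\infty$. Their relative anticanonical classes are $mf_0+g$ and $Nf_i$, for all $z$.

Let $\square$ be the set of $\chi=\sum\chi_if_i$ with $0\le\chi_0<m$ and $0\le\chi_i<N$ for $i\ne0$, ordered lexicographically. Each translate of $\square$ gives a full exceptional collection of line bundles on each $Z_z$.

\subsection{Critical values}
Put $x_i=\langle f_i,\hat\sigma\rangle$, and let $q_i$ be the coordinates of $e^t$ in the basis $f_i$. The critical equations for $Y$ are
\[ \prod_l(x_0+g_l(x))=q_0,\qquad x_i^N\prod_l(x_0+g_l(x))^{g_{li}}=q_i\quad(i\neq0). \]
Choose roots $v_0^m=q_0$, $v_\infty^N=q_\infty v_0^{n+1}$, and $v_i^N=q_i$ for $1\le i\le r$. As $v_0\to\infty$ with the other $v_i$ fixed, each choice gives one critical point with $x_i\sim v_i$. These account for all $mN^{r+1}$ critical points, and
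\begin{equation}\label{eq expansion}
u=mv_0+N\sum_{i\ne0}v_i-\frac1{2v_0}\sum_l\big(g_l-\tfrac gm\big)(v)^2+O(v_0^{-2}).
\end{equation}
Let $\Xi\subset\hat\bT=\hat M\otimes\C^*$ be the hypersurface where values collide. Call a component \emph{vertical} if it is invariant under the central torus $\hat M^W\otimes\C^*$.

\begin{lemma}\label{lem vertical}
Each vertical component has the form $q_i=q_{i'}$, with $i,i'$ in one block. At its generic point, and also at a generic central point, critical points with the same value are conjugate under $W$.
\end{lemma}

\begin{proof}
Suppose that branches $v$ and $v'$ have the same value along a vertical component. The central torus lets us send $v_0$ to infinity and scale each block separately. By \eqref{eq expansion} we get $v_0'=v_0$ and $v'_\infty=v_\infty$, and $v_i'=\omega_iv_i$ with $\omega_i^N=1$, where $\sum(1-\omega_i)v_i=0$ on each block. Since we are on a hypersurface, only one block has some $\omega_i\neq1$.

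The quadratic form in \eqref{eq expansion} is $W$-invariant, and it is nonzero on the traceless part of that block. Hence $\sum(1-\omega_i^2)v_i^2$ vanishes on the hyperplane $\sum(1-\omega_i)v_i=0$, so it has rank at most two. As $N$ is odd, exactly two $\omega_i$ differ from $1$. Two pairs with the same sum and sum of squares agree, so $v'$ is a transposition of $v$.

At a generic central point, equality of values gives an equality between two sums of $k_a$ roots of unity of order dividing $N$, for each block. Since $N>2r$ is prime, the summands agree up to order.
\end{proof}

Choose a real parameter $\zeta_*$ with $v_0\gg v_1\gg\dots\gg v_r\gg v_\infty>0$, and with $v_0$ so large that only the linear terms of \eqref{eq expansion} matter. When $\re t=\zeta_*$, the values form nested regular polygons, with one level for each stage of the tower. Let $\gamma_\chi$ be the vanishing path at $\zeta_*$ obtained by transporting the horizontal ray of the positive critical point from $\zeta_*+2\pi i\chi$. It spirals around each successive polygon. The $\gamma_\chi$ with $\chi\in\square$ form a distinguished system in lexicographic order, because at the first level where two of them separate, their angles differ by less than $2\pi$.

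Through this system, the group $\Gamma=\pi_1(\hat\bT-\Xi,e^{\zeta_*})$ acts on exceptional collections indexed by $\square$. Let $\deg\colon\Gamma\to\hat M$ be the natural map. Let $\beta_\nu\in\Gamma$ be the loop of degree $\nu$ with $\re t=\zeta_*$. Write $\mathbf O(\nu)$ for the collection $(\cO(\chi+\nu))_{\chi\in\square}$.

\begin{lemma}\label{lem boxes}
On $Y$ we have $\gamma\,\mathbf O(\nu)=\mathbf O(\nu+\deg\gamma)$ for all $\gamma\in\Gamma$. On the special fibre $Z_0$ the same formula holds for the loops $\gamma=\beta_\mu$.
\end{lemma}

\begin{proof}
Let $E$ be the thimble of $\gamma_0$, so that the thimble of $\gamma_\chi$ is $E\otimes\cO(\pm\chi)$. If the sign is $+$, then semiorthogonality shows that the cone of $\cO\to E^\vee\otimes E$ is right orthogonal to all of $\mathbf O(0)$. The cone therefore vanishes, and $E$ is a line bundle. If the sign were $-$, the same argument with Serre duality would make the self-dual object $E^\vee\otimes E$ a shift of $\omega_Y^{-1}$, which is impossible. The first claim now follows from Theorem~\ref{thm toric}.

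For the second claim, the path systems for $\square$ and its translates differ by moves of the following kind. Within one polygon, the first cluster of paths is taken around the other clusters, without being rotated. This adds the relative anticanonical class of that stage to their labels $\chi$. For any projective bundle, mutating the first component of Orlov's decomposition through the others tensors it by the relative anticanonical bundle, up to shift. So the moves act on $Z_0$ as claimed.
\end{proof}

\subsection{Quantization}
Let $\tilde D_h$ be the Rees algebra of the sheaf of universally twisted differential operators on $\Fl$. It is a graded $\C[z,h]$-algebra. Modulo $h$ it is the ring of functions on $\tilde{\mathfrak g}$, and at $(z,h)=(0,1)$ it is $D_{\Fl}$. Let $\rho=(k-1,\dots,1,0)$ in each block. Consider the weakly $\hat G$-equivariant graded modules
\[ P_\chi=(\cO_{\hat V}\boxtimes\tilde D_h)\otimes_\cO\cO(\chi-\rho),\qquad \chi\in\hat M. \]
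Modulo $h^k$ they are sheaves on $\hat V\times\tilde{\mathfrak g}$, so they can be restricted to $Z$.

Let $\sD$ be the dg category with objects $P_\chi$ whose morphism complexes are computed on $Z$ modulo $h^k$, followed by the inverse limit over $k$ in each degree. Modulo $h$ such a complex is $\mathrm R\Gamma(Z,\cO(\chi'-\chi))$, which is perfect over $\C[z]$. So the limit stabilizes in each degree, and the morphism complexes are perfect over $\C[z,h]$. We pass to twisted complexes and write $\sD_{z,h}$ for the fibres. We have three properties.
\begin{itemize}
\item $\sD_{z,0}=\D(Z_z)$.
\item $\sD_{z,h}$ depends only on the $\C^*$-orbit of $(z,h)$.
\item Tensoring by $\cO(\nu)$, for $\nu\in M$, identifies $\sD_{\nu,1}$ with $\sD_{0,1}$ and sends $P_\chi$ to $P_{\chi+\nu}$. This fixes our sign convention for $z$. Central characters act by autoequivalences.
\end{itemize}
The set of $(z,h)$ where a graded perfect complex vanishes is open and $\C^*$-invariant. If it contains the origin, it is everything. In particular $\mathbf P(\nu)=(P_{\chi+\nu})_{\chi\in\square}$ is an exceptional collection relative to $\C[z,h]$.

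Now let $\cH$ be the triangulated category of weakly $\tilde G$-equivariant $\cO_{\tilde V}\boxtimes D_\Fl$-modules generated by the analogous objects $P_\chi$, for $\chi\in\tilde M$. It does not depend on $N$.

\begin{lemma}\label{lem stable range}
Fix a finite subset of $\tilde M$. For $N\gg0$, the corresponding $P_\chi$ generate the same category in $\sD_{0,1}$ as in $\cH$.
\end{lemma}

\begin{proof}
The added coordinates have positive $e_\infty$-degree, so morphisms in $\cH$ may be computed on $\hat V$. It suffices to show, for bounded $\mu\in\tilde M$, that $\cO(\mu)$ has the same cohomology on $[(\hat V\times\tilde{\mathfrak g})/\hat G]$ as on $Z$. The complement of $Z$ has codimension at least $N_0$, so this holds in degrees below $N_0-1$. On the stack, cohomology vanishes above degree $\dim\Fl$. On $Z$ we push down the tower. By \eqref{eq quot}, each stage produces a complex built from line bundles whose weights and cohomological degrees are bounded independently of $N$. So the cohomology on $Z$ also lies in a bounded range.
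\end{proof}

\subsection{Specializing the relations}
The \emph{dominant tube} is the convex set of $t\in\hat M_\C$ with $\re t_i>\re t_{i'}$ whenever $i<i'$ lie in one block.

\begin{theorem}\label{thm relations}
The collection $\mathbf P(0)$ extends to a Stokes structure $\cF_N$ in $\sD_{0,1}$ over the closed dominant tube, with the following properties.
\begin{enumerate}
\item Translation by $2\pi i\chi$, for central $\chi$, tensors $\cF_N$ by $\cO(\chi)$.
\item For all $\chi\in\hat M$, the horizontal thimble of the positive critical point at $\zeta_*+2\pi i\chi$ is $P_\chi$.
\item Continue $\mathbf P(0)$ along any path in $\hat\bT-\Xi$ towards a generic point of $\Xi$. Then local thimbles at critical points that are not conjugate under $W$ are orthogonal.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider the relation
\begin{equation}\label{eq relation}
\gamma\,\mathbf P(\nu)=\mathbf P(\nu+\deg\gamma).
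\end{equation}
The set of $(z,h)$ where it holds is open and $\C^*$-invariant. Indeed, an exceptional object $E$ agrees with $P_\chi$ exactly where the cone of $\RHom(P_\chi,E)\otimes P_\chi\to E$ vanishes.

By Lemma~\ref{lem boxes}, the relation holds at the origin for $\gamma=\beta_\mu$, and hence everywhere. For arbitrary $\gamma$ and $\nu=0$, it holds at $(\rho,0)$. It therefore holds at $(\rho,1/k)$ for $k\gg0$, and so at $(k\rho,1)$. Equivalently, it holds in $\sD_{0,1}$ for $\nu=k\rho$. From now on we work in $\sD_{0,1}$.

Project $\hat\bT-\Xi$ to the quotient of $\hat\bT$ by the central torus. Over a Zariski open set this is a topological fibration with connected fibre. The fundamental group of the fibre therefore has image a finitely generated normal subgroup $H\subset\Gamma$. Its elements have central degree, and it contains the meridians of all non-vertical components of $\Xi$.

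Choose one $k$ that works for a finite set of generators of $H$. Central characters act by autoequivalences, so \eqref{eq relation} holds for all $\gamma\in H$ and all $\nu\in k\rho+\hat M^W$. For arbitrary $\nu$, put $\beta=\beta_{\nu-k\rho}$. For $\gamma\in H$, normality gives
\[ \gamma\,\mathbf P(\nu)=\beta\,(\beta^{-1}\gamma\beta)\,\mathbf P(k\rho)=\beta\,\mathbf P(k\rho+\deg\gamma)=\mathbf P(\nu+\deg\gamma). \]

By Lemma~\ref{lem vertical}, the dominant tube meets no vertical component. The fundamental group of the complement of $\Xi$ in the tube is thus generated by meridians that lie in $H$ and have degree zero. This gives $\cF_N$, together with (1) and (2).

For (3), we need only consider non-vertical components, again by Lemma~\ref{lem vertical}. By normality their meridians fix every collection in the $\Gamma$-orbit of $\mathbf P(0)$. So we have a Stokes structure near the point in question. Move from that point by $s\delta$, for a generic vector $\delta$. The values coming from a critical point $\hat\sigma$ become $u+s\langle\delta,\hat\sigma\rangle+o(s)$. A small circle in $s$ is a full twist of these clusters. Hence the Serre functor of the local category preserves the category of each cluster, and these categories are mutually orthogonal.
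\end{proof}

\section{Descent to \texorpdfstring{$G$}{G}}\label{sec descent}

From now on $C$ and $\epsilon$ denote large and small positive constants, which may change from line to line.

\subsection{The limiting potential}
Define a positive definite $W$-invariant form on $\tilde M_\R$ by
\[ b(p,p)=p_0^2+\frac1c\sum_{i=1}^rp_i^2+\frac1c\Big(\sum_{i=0}^rp_i\Big)^2. \]
Let $a$ be the inverse form, and let $|\cdot|$ be its Hermitian norm. For $t\in\tilde M_\C$ consider the function
\begin{equation}\label{eq gaussian}
\sum_{j=0}^ns_j+\tfrac12b(p,p)\qquad\text{on}\qquad\Big\{(s,p)\in(\C^*)^{n+1}\times\tilde M_\C\ :\ e^p\prod s_j^{\tilde Q_j}=e^t\Big\}.
\end{equation}
At a critical point, $\sigma=b(p)$ satisfies $s_j=\langle\tilde Q_j,\sigma\rangle$, and
\[ u=(n+1)\sigma_0+\tfrac12a(\sigma,\sigma),\qquad du=\langle dt,\sigma\rangle. \]
Put $\tau=\re\sigma$. The constraint gives
\begin{equation}\label{eq real}
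a(\tau)=\re t-\sum_j\tilde Q_j\log|s_j|.
\end{equation}
Pairing with $\tau$, we obtain
\begin{equation}\label{eq E1}
\big|\,|\tau|^2-\langle\re t,\tau\rangle\big|\le C(1+|\tau|)\log(2+|\sigma|).
\end{equation}
Since $\re a(\sigma,\sigma)=|\tau|^2-|\im\sigma|^2$, a critical point of depth at most $K\geq0$ satisfies
\begin{equation}\label{eq E2}
|\sigma|\le C\big(1+|\re t|+\sqrt K\big).
\end{equation}
The $s_j$ are then also bounded away from zero, because $\prod s_j=e^{t_0-p_0}$. Compact analytic subsets of affine space are finite, so the critical values form a spectrum.

\subsection{The limit $N\to\infty$}
For $\lambda>0$, let $y^+$ be the critical point of the mirror of $Y$ with $x_0^+=1+\lambda$ and $x_i^+=1$ for $i\ne0$. Its coordinates of weight $\tilde Q_j$ all equal $\lambda$. Let $u^+$ be its value and $\hat\zeta(\lambda)$ its real, central parameter.

\begin{lemma}\label{lem top}
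There are constants $R_0$ and $\epsilon$ with the following property. Let $\lambda\ge R_0/N_0$, let $\eta\in\tilde M_\R$ lie in a fixed bounded set, and let $N\gg0$. Then each critical point with $\re t=\hat\zeta(\lambda)+\eta$ satisfies
\[ \re u-u^+\le\re\langle\eta,\hat\sigma\rangle-\frac{\epsilon N_0}{1+\lambda}\,|x-x^+|^2. \]
\end{lemma}

\begin{proof}
In this proof $C$ and $\epsilon$ are independent of $c$. Put $\ell_w=\log|y_w/y_w^+|$, so that $\sum\ell_ww=\eta$. Pairing with $\hat\sigma$ gives
\[ \re u-u^+-\re\langle\eta,\hat\sigma\rangle=-\sum_wy_w^+\,\psi(y_w/y_w^+),\qquad\psi(y)=1-(1-\log|y|)\re y. \]
We have $\psi(y)\ge\epsilon|y-1|^2$ for $|y|\le2$, and $\psi(y)\ge-C|y-1|^2$ for all $y$. The weights $\tilde Q_j$ thus contribute at most $C|x-x^+|^2/\lambda$ to the right side. Let $\ell=\max(0,\ell_{f_0},\dots,\ell_{f_\infty})$. If $\ell\le\log2$, the claim follows for large $R_0$.

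Suppose that $\ell>\log2$. We have $\ell_{\tilde Q_j}\le\ell+O(\log N)$. The $f_0$-component of $\sum\ell_ww=\eta$ then gives $\sum_j|\ell_{\tilde Q_j}|\le2N_0\ell$. The other components give $|\ell_{f_i}|\le C\ell/c$ for $i\neq0$. Hence $\ell=\ell_{f_0}$, and some $\ell_{\tilde Q_j}$ is negative.

Put $d=\max_{i\ne0}|x_i-1|$. Since $y_{\tilde Q_j}=x_0-1+O(d)$ has modulus less than $\lambda$, we get $(1+\lambda)e^\ell\le Cd$. As $d\le1+e^{C\ell/c}$, this forces $\ell\le C$. For large $c$ it follows that $|x_i|\le2$ for $i\ne0$, and that $|x-x^+|\le Cd$. The weights $f_i$ with $i\neq0$ now contribute at most $-\epsilon cN_0d^2$, and the rest at most $CN_0d^2$. The claim follows for large $c$.
\end{proof}

We identify $t\in\tilde M_\C$ with the parameter $t-(n+1)(\log N_0)e_0$ for $Y$, and rescale the values by $\bar u=N_0(u-N_0-(r+1)N)$.

\begin{lemma}\label{lem limit}
Let $t$ lie in a compact set. The critical points for $Y$ with $\re\bar u$ bounded below and $|\im\bar u|\le N_0$ converge, with multiplicities, to those of \eqref{eq gaussian}.
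\end{lemma}

\begin{proof}
Write $x_i=e^{\xi_i/N_0}$ and $y_{\tilde Q_j}=s_j/N_0$. Put $A_0=1$, and $A_i=N/N_0$ for $i\neq0$. Apply Lemma~\ref{lem top} with $\lambda=R_0/N_0$, after translating by $O(1/N)\,c_1(Y)$. It shows that the $\xi_i$ may be taken bounded, so that $(s,\xi)$ lies in a fixed compact set. Setting the repeated coordinates of each weight $f_i$ equal, the rescaled potential is
\[ \sum_js_j+\sum_iA_iN_0^2\big(e^{\xi_i/N_0}-1-\xi_i/N_0\big)+N_0\sum_iA_i\xi_i. \]
The $e_\infty$-component of the constraint says that $\sum A_i\xi_i\in2\pi i\Z$. The bound on $\im\bar u$ forces this sum to vanish. With $p_i=A_i\xi_i$, the potential converges uniformly on compact sets to \eqref{eq gaussian}, whose critical points are isolated.
\end{proof}

So $\cF_N(t,\Omega)$ makes sense for $N\gg0$ whenever $\Omega$ is a region for \eqref{eq gaussian}. For $R\ge R_0$, let $\sigma^+$ have $\sigma_0=R$ and all other coordinates zero. Let $\zeta(R)$ be its real parameter, and now write $u^+$ for its value. This is the limit of $y^+$ with $\lambda=R/N_0$. When $\re t=\zeta(R)$, all critical points satisfy
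\begin{equation}\label{eq ray}
u^+-\re u\ge\epsilon|\sigma-\sigma^+|^2,\qquad|\tau-\sigma^+|\le C\log(2+|\sigma-\sigma^+|).
\end{equation}
The first inequality is the limit of Lemma~\ref{lem top}. For the second, put $\alpha=\sum_j\max(0,-\log|s_j/R|)\,\tilde Q_j$. By \eqref{eq real}, $a(\tau-\sigma^+)$ equals $\alpha$ up to the stated logarithmic error. Also $\langle\alpha,\tau-\sigma^+\rangle\le0$, so $\alpha$ itself is bounded by that error.

\begin{proposition}\label{prop explicit}
Let $R\gg0$, and let $t$ lie in the closed dominant tube, close to $\zeta(R)$. The critical points with $u^+-\re u\le R^{3/2}$ are nondegenerate, and are labelled by weights $\chi\in\tilde M$. Their values $u_\chi$ satisfy $u^+-\re u_\chi\asymp|\chi|^2$ at $\zeta(R)$. For $K$ in this range and $N\gg0$, the category $\cF_N(t,K)$ is generated by the $P_\chi$ with $-\re u_\chi<K$.
\end{proposition}

\begin{proof}
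By \eqref{eq ray}, these points lie in the ball $|\sigma-\sigma^+|\le CR^{3/4}$. There the map $\sigma\mapsto a(\sigma)+\sum\tilde Q_j\log s_j$, with principal logarithms, has derivative $a+O(1/R)$ and is injective. Composing its inverse with $u$ gives a function $U$ with Hessian $b+O(1/R)$. The critical values are $u_\chi(t)=U(t-2\pi i\chi)$.

At $\zeta(R)+2\pi i\chi$ the value $u_\chi$ is the rightmost one, and we claim that its horizontal thimble is $P_\chi$. Start from $\zeta_*+2\pi i\chi$ and vary only the real part of the parameter. First move to $\hat\zeta(\lambda)$ with $\lambda$ very large, keeping $v_0$ very large. Then decrease $\lambda$ to $R/N_0$. The positive critical value stays strictly rightmost, by \eqref{eq expansion} and Lemma~\ref{lem top}. The claim follows from Theorem~\ref{thm relations}(2).

Now fix $\chi$, and move $\im t$ along the segment to $2\pi\chi$. Put $H(y)=u^+-\re U(\zeta(R)+iy)$. Suppose that $u_{\chi'}$ has the same real part as $u_\chi$ at some time. Then $H(y')=H(y)$, where $y=\im t-2\pi\chi$ and $y'=\im t-2\pi\chi'$. The rate at which $u_{\chi'}$ moves left relative to $u_\chi$ is a positive multiple of
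\[ \langle\nabla H(y)-\nabla H(y'),y\rangle=\tfrac12b(y-y',y-y')+O\big(R^{-1/4}|y-y'|\big)>0. \]
This strict inequality persists for $N\gg0$ and for $t$ generic in the open tube, where no value collides with $u_\chi$ on the segment. So the set of values to the right of $u_\chi$ only shrinks. At the starting point, the horizontal thimble of $u_\chi$ therefore agrees with $P_\chi$ modulo the category of the values to its right. The result follows by induction on depth.
\end{proof}

\subsection{Descent}
Let $p^*\colon\D(\tilde\fX)\to\cH$ be pullback along $\tilde V\times\Fl\to\tilde V$. Its right adjoint $p_*$ is de Rham cohomology along $\Fl$, and its left adjoint is a shift of $p_*$. Write $V_\mu$ for the bundle associated to the irreducible representation of highest weight $\mu$.

By the Borel--Weil--Bott theorem, $p_*P_\chi=0$ unless $\chi$ is regular. If $\chi$ is regular with dominant conjugate $\mu+\rho$, then $p_*P_\chi$ is a shift of $V_\mu$. Weakly equivariant $D_\Fl$-modules are modules for the pair formed by the Lie algebra and a Borel subgroup, and induced modules correspond to Verma modules. So the BGG resolution \cite{BGG} builds $p^*V_\mu$ from the $P_\chi$ with $\chi\in W(\mu+\rho)$.

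Call a thick subcategory of $\cH$ \emph{symmetric} if $p^*p_*$ preserves it. The $P_\chi$ for a $W$-invariant set of weights generate a symmetric subcategory. The functor $p^*p_*$ is self-adjoint up to shift. Hence, if two terms of \eqref{eq cut} are symmetric, so is the third, and the thick closures of their images under $p_*$ again satisfy \eqref{eq cut}.

\begin{theorem}\label{thm graded}
For central $t\in\tilde M_\C$, the thick closure $\cF(t,\Omega)$ of $p_*\cF_N(t,\Omega)$ is independent of $N\gg0$. It is a Stokes structure in $\D(\tilde\fX)$ for \eqref{eq gaussian}, with the following properties.
\begin{enumerate}
\item Translation by $2\pi i\chi$, for central $\chi$, tensors $\cF$ by $\cO(\chi)$.
\item Let $K\ge2+|t|$. There are at most $K^C$ critical points of depth less than $K$, even for non-central $t$. The category $\cF(t,K)$ lies in the one generated by the $V_\mu$ with $|\mu|\le K^C$. If $|\mu|\le K$, then $V_\mu\in\cF(t,K^C)$.
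\item For $N\gg0$ and a generic central parameter for $Y$, the functor $p_*$ kills the category of any path in $\Omega$ from the value of a non-regular critical point.
\end{enumerate}
\end{theorem}

\begin{proof}
Join $t$ to $\zeta(R_0)$ by a segment, and continue along the curve $\zeta(R)$. We choose half-planes along this path which values can only enter, starting at depth $K$. On the segment, \eqref{eq E2} allows the square root of the depth to grow linearly, ending at depth $K_1\le CK^2$. On the curve, \eqref{eq ray} shows that the relative depth $d=u^+-\re u$ of a value changes at rate at most $C\log(2+d)$. So at $R=K_1+C$ the half-plane has relative depth $O(R\log R)$, and Proposition~\ref{prop explicit} applies there. We perturb the path to be generic among central paths.

First fix $N$, and allow the $e_\infty$-coordinate to vary slightly. Each value then comes from one $W$-orbit, by Lemma~\ref{lem vertical}. Distinct values have distinct real parts at the endpoint, by homogeneity. Proposition~\ref{prop explicit} thus gives a chain of symmetric subcategories that adds one value at a time. By Lemma~\ref{lem continuation}, every $\cF_N(t,\Omega)$ is a symmetric subcategory of $\cH$, where we use Lemma~\ref{lem stable range}. So the images under $p_*$ form a Stokes structure. A non-regular critical point stays non-regular along the path, and at the endpoint it has a non-regular label $\chi$. Its component is killed by $p_*$ there, and hence after any mutation. This proves (3).

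For the limiting spectrum, distinct values also have distinct real parts at the endpoint. Otherwise some $u_\chi-u_{\chi'}$ would be a nonzero imaginary constant for central $t$. But along $\zeta(R)$ we have
\[ u_\chi=u^+-2\pi iR\chi_0-2\pi^2b(\chi,\chi)+O(1/R), \]
so any constant difference is real. Lemma~\ref{lem continuation}(2) now expresses $\cF_N(t,\Omega)$ in terms of categories and steps that do not depend on $N$.

Part (1) is inherited from $\cF_N$. The first two claims of (2) follow from Lemma~\ref{lem continuation}(1) along our path. For the last claim, start at $\zeta(R)$ with $R=CK^2$, where Proposition~\ref{prop explicit} provides $V_\mu$, and move to $t$ along a segment.
\end{proof}

\section{Windows}\label{sec windows}

The last coordinate of $\tilde V$ is a section $\phi$ of $L=\cO(e_0)$, and $\fX\subset\tilde\fX$ is the locus $\phi\neq0$. We now write parameters as $t+t_0e_0$, with $t$ in a compact subset of $M_\C$ and $\re t_0=-R$. A quantity is \emph{polynomial} if it is bounded by a fixed power of $R$. We always take $R$ large in terms of the compact set and the exponents involved.

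\subsection{Vacua}

\begin{lemma}\label{lem dichotomy}
Each critical point of polynomial depth is either \emph{slow}, meaning that $|\sigma_0|\le e^{-\epsilon R}$, or \emph{fast}, meaning that $\re\sigma_0\le-\epsilon R$.
\end{lemma}

\begin{proof}
Fix a small $\delta>0$. If $|\tau|\ge\delta R$, then \eqref{eq E1} and \eqref{eq E2} show that the point is fast. Otherwise \eqref{eq real} puts $e_0$ within $C\delta$ of the cone spanned by the $\tilde Q_j$ with $|s_j|\le e^{-\delta R}$. There are finitely many cones, so $e_0$ lies in this one if $\delta$ is small. Then $\sigma_0$ is a fixed linear combination of those $s_j$.
\end{proof}

Since $\partial u/\partial t_0=\sigma_0$, slow values converge exponentially as $R\to\infty$. For slow points the term $R\tau_0$ in \eqref{eq E1} is negligible, so \eqref{eq E1} and \eqref{eq E2} hold without the contribution of $t_0$. Locally the slow points thus form a bounded finite cover of a punctured neighbourhood of $e^{t_0}=0$. This cover extends analytically across $e^{t_0}=0$.

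We call the limit points $\sigma\in\ft$ the \emph{vacua} at $t$. Their values $u=\frac12a(\sigma,\sigma)$ form a spectrum, and $du=\langle dt,\sigma\rangle$.

\begin{lemma}\label{lem large radius}
Let $\theta$ be generic, and let $|\re t+R'\theta|\le1$ with $R'\gg0$. Then $e^t\notin\Delta$, and each vacuum with $0<|\sigma|\le e^{\epsilon R'}$ satisfies $\re\langle\theta,\sigma\rangle\le-\epsilon R'$. Consequently, no branch of nonzero vacua over $\fz$ has constant value.
\end{lemma}

\begin{proof}
Since $\sum Q_j=0$, we may replace $|s_j|$ by $|s_j|/|\sigma|$ in the $M$-component of \eqref{eq real}. For $\sigma\ne0$, the weights with $|\langle Q_j,\sigma\rangle|<\epsilon|\sigma|$ do not span. Hence $a(\tau)+R'\theta$, projected to $M_\R$, is within a bounded distance of a cone spanned by fewer than $r$ weights. As $\theta$ is generic, $|\tau|$ is at least a fixed multiple of $R'$. Now \eqref{eq E1} gives the inequality. The same reasoning, applied to $\log|\kappa(x)|$ as $|x|\to\infty$, shows that $e^t\notin\Delta$.

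A branch with constant value is finite over $\fz$, so it reaches this region. It has $\langle\theta,\sigma\rangle=0$, so it is the zero branch.
\end{proof}

\subsection{Restriction to $\fX$}

\begin{proposition}\label{prop restriction}
For $t\in\fz$ and each half-strip $\Omega$ whose boundary contains no vacuum value, there is a finitely generated thick subcategory $\cG(t,\Omega)\subset\D(\fX)$. These satisfy Definition~\ref{def stokes} for half-strips, increase with $\Omega$, and exhaust $\D(\fX)$. Translation by $2\pi i\chi$ tensors them by $\cO(\chi)$.
\end{proposition}

\begin{proof}
We work with half-strips of polynomial depth. Put $\beta=e^{-\epsilon R/2}$, with $\epsilon$ as in Lemma~\ref{lem dichotomy}. Call a height $h$ \emph{free} if it differs by more than $2\beta$ from the height of every slow value, down to a sufficiently large polynomial depth.

\emph{Step 1. Let $h$ be free, and let $E$ belong to a half-strip below $h+\beta$. Then $E\otimes L^{-k}$ belongs to a half-strip below $h-\beta$, for all polynomial $k\ge1$.}

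Increase $\im t_0$ by $2\pi k$, while lowering the upper edge steadily from $h+\beta$ to $h-\beta$. Fast values descend with speed at least $\epsilon R$, and slow values do not reach the edge. By \eqref{eq E2}, the left edge can outrun all values and still end at polynomial depth. Apply Lemma~\ref{lem continuation}(1) and Theorem~\ref{thm graded}(1).

In particular, if $E$ belongs to a thin half-strip around a free height, then $\Hom(E\otimes L^{-1},E)=0$. So $\phi$ acts by zero on $E$, and $E|_\fX=0$.

\emph{Step 2. If $E$ lies below a free height and $F$ above it, then $\Hom^\bullet(E|_\fX,F|_\fX)=0$.}

This group is the colimit over $k$ of $\Hom^\bullet(E,F\otimes L^k)$, and by Step~1 the terms vanish for polynomial $k\geq0$. Let $\mathcal K$ be the Koszul complex on homogeneous generators of $\C[\tilde V]^G$. A representation of $G$ with highest weight $\mu$ occurs in its cohomology only in degrees at most $C(1+|\mu|)$. Indeed, the highest weight vectors form a finite module over a finitely generated algebra with no $G$-invariants of positive degree. Filtering this module by graded domains gives closed weight cones that do not contain $e_0$.

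By Theorem~\ref{thm graded}(2), it follows that $\Hom^\bullet(E,F\otimes\mathcal K\otimes L^k)=0$ for all $k$ beyond a polynomial bound. The complex $\mathcal K\otimes L^k$ relates $L^k$ to lower powers, so the vanishing extends to all $k\ge0$ by induction.

\emph{Step 3. Independence of $t_0$.}

Call a parameter \emph{good} if all fast values of the depth under consideration have free height. There are polynomially many values. As $\im t_0$ varies, fast values descend quickly while slow ones barely move. So the bad parameters have exponentially small measure in each unit interval of $\im t_0$.

At a good parameter, take the thick closure of $\cF(t+t_0e_0,\Omega)|_\fX$. Cutting $\Omega$ into thin half-strips and using Step~1, we see that it depends only on the set of slow values in $\Omega$. By Step~2 it satisfies \eqref{eq cut}, since a cut may be moved to a nearby free height.

Suppose that $\partial\Omega$ is at distance at least $R^{-l}$ from the vacuum values, for a fixed $l$. By counting, we may move $\partial\Omega$ slightly so that it is at distance at least $R^{-l'}$ from all values, for some fixed $l'$. Values move with polynomial speed. So two good parameters within distance $R^{-l''}$ give the same category, for $l''$ large enough. Any two good parameters are joined by a chain of such steps, also as $R$ increases. The category is therefore independent of the good $t_0$, and locally constant in $(t,\Omega)$. This is $\cG(t,\Omega)$. The remaining claims follow from Theorem~\ref{thm graded}(1) and (2).
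\end{proof}

Call $t\in\fz$ \emph{admissible} if no nonzero vacuum has a real value. Such $t$ have full measure, by Lemma~\ref{lem large radius}. For admissible $t$, let $\cW_t$ be the category of a thin half-strip around $[0,\infty)$. Let $\cG_t^+$ and $\cG_t^-$ be the unions of the categories of half-strips above and below the real axis. This gives the decomposition in Theorem~\ref{thmA}, and part (1).

\subsection{The local system}
Fix $t_*\in\fz$. For small $\delta>0$ put
\[ \Omega_\delta=[-\delta,\infty)+i[-\delta,\delta],\qquad\Omega'_\delta=[\delta,\infty)+i[-\delta,\delta]. \]
Let $\cN=\cG(t_*,\Omega'_\delta)$, and let $\cE=\cG(t_*,\Omega_\delta)/\cN$ be the Verdier quotient. For admissible $t$ near $t_*$, the category $\cN$ is generated by its parts above and below the real axis. Hence $\cE$ inherits a three-term decomposition, with middle term $\cW_t$.

\begin{theorem}\label{thm local system}
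If $e^{t_*}\notin\Delta$, then the image of $\cW_t$ in $\cE$ is the same for all admissible $t$ near $t_*$.
\end{theorem}

It follows that each projection $\cW_t\to\cW_{t'}$ is the identification through this common image. So these functors are equivalences, compatible with composition, which proves Theorem~\ref{thmA}(2).

\begin{proof}
Take $\delta=R^{-l}$ with $l$ large, and let $U$ be the ball of radius $\delta'=\delta/R^2$ around $t_*$ in $M_\C$. By the count in Step~3 above, we may choose $t_0$ so that no fast value meets $\Omega_\delta$ for any $t\in U$. No slow value crosses the boundary of $\Omega_\delta$ or of $\Omega'_\delta$ over $U$.

Divide the critical points with values in the square $\Omega_\delta-\Omega'_\delta$ into two $W$-invariant classes. The \emph{inner} points tend to $\sigma=0$ as $R\to\infty$. The \emph{outer} points tend to nonzero vacua at $t_*$ with value $0$. For $N\gg0$ we divide the critical points for $Y$ in the same way.

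Choose a dominant real vector $\nu$, of length less than one, that pairs nontrivially with each of those vacua. Consider the disk $t_*+z\delta'\nu$, for $|z|\le1$. At its centre, all values in the square are exponentially small. On its boundary, inner values are $o(\delta')$ and outer values have modulus at least $\epsilon\delta'$. Perturb the disk so that it meets $\Xi$ only at generic points. Theorem~\ref{thm relations}(3) then supplies the hypothesis of Lemma~\ref{lem orthogonal}, for the thimbles of the square joined to $+\infty$ along the upper edge of $\Omega_\delta$.

So the inner thimbles generate a fixed orthogonal summand. Horizontal thimbles agree with such thimbles modulo $\cF_N(\Omega'_\delta)$. Hence the category generated by $\cF_N(\Omega'_\delta)$ and the horizontal inner thimbles is constant over the part of $U$ in the closed dominant tube.

Now take a generic central parameter and apply $p_*$. By Theorem~\ref{thm graded}(3), only regular inner points contribute. We claim that they satisfy $|\sigma|\le C|\sigma_0|$. Put $x=(\sigma_1,\dots,\sigma_r)/\sigma_0$, so that $s_j=\sigma_0(1+\langle Q_j,x\rangle)$. The critical equations read $\kappa_i(x)=e^{t_i-p_i}$, and $|p_i-p_{i'}|\le C|\sigma_i-\sigma_{i'}|$ within a block. Therefore, as $R\to\infty$, we have $\kappa(x)\to e^{t_*}$ and
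\[ |x|\,\frac{|\kappa_i(x)-\kappa_{i'}(x)|}{|x_i-x_{i'}|}\le C|\sigma|\longrightarrow0. \]
Since $e^{t_*}\notin\Delta$, the vectors $x$ stay bounded, which proves the claim. In particular, regular inner values are exponentially small.

The category $\cW_t$ is locally constant off the closure of the set where a nonzero vacuum has value in $[0,\infty)$. This set is subanalytic, and its complement has finitely many components at $t_*$. By curve selection, each contains a point $t\in U$ where the values of nonzero vacua are at distance at least $(\delta')^C$ from the ray.

At such a point, take the half-strip around the ray with half that distance as its margin. It contains all regular inner values, and no other regular value. By Step~3 above, its category restricts to $\cW_t$. So $\cN$ and $\cW_t$ generate the same thick subcategory for each component, as required.
\end{proof}

\subsection{Large radius}

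\begin{theorem}\label{thm large radius}
Let $\theta$ be generic. For admissible $t$ with $|\re t+R\theta|\le1$ and $R\gg0$, restriction is an equivalence $\cW_t\to\D(X_\theta)$. It commutes with transport within this region.
\end{theorem}

\begin{proof}
Put $L_\theta=\cO(\theta)$, and choose $d$ such that the sections of $L_\theta^d$ cut out the unstable locus. As $t$ moves in the direction $i\theta$, all nonzero vacua of depth at most $e^{\epsilon R}$ descend, by Lemma~\ref{lem large radius}. Let $E$ belong to a thin half-strip of at most this depth, around a nonzero height. As in Step~1 above, $\Hom(E\otimes L_\theta^{-d},E)=0$, so $E$ vanishes on $X_\theta$.

It follows that transport commutes with restriction. Also, a fixed object of $\D(\fX)$ lies at depth $O(R^2)$, by Lemma~\ref{lem continuation}(1) and \eqref{eq E2}. So the image of $\cW_t$ generates $\D(X_\theta)$. It remains to prove full faithfulness at one point of the region.

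Let $E$ generate $\cW_t$, for generic $t$. For a small $\delta>0$, put $R(s)=R(1+s/R)^\delta$, and follow the path
\[ t(s)=t-(R(s)-R)\theta+is\theta,\qquad s\ge0. \]
By \eqref{eq E2}, a left edge at depth $C(R+s)^2$ outruns all values. To its right, a nonzero vacuum satisfies
\[ \frac{d}{ds}\im u=\re\langle\theta,\sigma\rangle-\frac{\delta R(s)}{R+s}\im\langle\theta,\sigma\rangle\le-(\epsilon-C\delta)R(s)<0. \]
So these values cross the real axis only downwards. Hence $E$ stays in $\langle\cW_{t(s)},\cG^-_{t(s)}\rangle$, and its component in $\cW_{t(s)}$ is the transport of $E$.

Take $s=2\pi k$ and $t'=t(s)-is\theta$. Then $E^-=E\otimes L_\theta^{-k}$ lies in $\langle\cW_{t'},\cG^-_{t'}\rangle$. Reversing the sign of $is\theta$, we find that $E^+=E\otimes L_\theta^k$ lies in $\langle\cG^+_{t'},\cW_{t'}\rangle$. Their components $E_0^\pm$ each generate $\cW_{t'}$, and their other components vanish on $X_\theta$. By semiorthogonality,
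\[ \Hom^\bullet_\fX(E_0^-,E_0^+)=\Hom^\bullet_\fX(E^-,E^+)=\Hom^\bullet_\fX(E,E\otimes L_\theta^{2k}). \]
For $k\gg0$ the last group is unchanged by restriction to $X_\theta$, by the quantization theorem \cite{HL}. So restriction is fully faithful on $\cW_{t'}$.
\end{proof}

Together with part (1), this proves Theorem~\ref{thmA}(3).

\subsection{Spherical pairs}
Call $t_*$ a \emph{conifold point} if, near $t_*$, the only nonzero branch of vacuum values that tends to $0$ is $f(t)^2$, where $f$ is a local coordinate vanishing at $t_*$.

\begin{proposition}\label{prop spherical}
At a conifold point, $\cE$ carries a spherical pair whose half-monodromies are the transport functors on the two sides of $f=0$.
\end{proposition}

\begin{proof}
As $f$ circles $0$, the value $f^2$ crosses the positive and negative real axes twice each. Its own component in $\cE$ is unchanged when it crosses the positive axis. The window is unchanged when it crosses the negative axis. We obtain
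\[ \cE=\langle\cW_-,\cB_+\rangle=\langle\cB_+,\cW_+\rangle=\langle\cW_+,\cB_-\rangle=\langle\cB_-,\cW_-\rangle. \]
So $\cB_\pm$ are admissible, and the four projection functors in the definition of a spherical pair \cite{KS,Don1} are mutations, hence equivalences. Those between $\cW_+$ and $\cW_-$ are the transport functors.
\end{proof}

This completes the proof of Theorem~\ref{thmA}.

\section{Examples}\label{sec examples}

\begin{proof}[Proof of Corollary~\ref{corB}]
The weights of $E^\vee$ have no positive entry. So any cone of weights containing $\theta=\sum e_i$ contains every $e_i$, and $\theta$ is generic. The quotient $X_\theta$ is the total space of $E^\vee$. The section defines an invariant function $\Phi$ on $V$, of weight one for the $\C^*$ that scales $E^\vee$.

The subcategories constructed above are generated by restrictions of mutations of the bundles $V_\mu$, and so by $\C^*$-equivariant objects. The decompositions, the quotients $\cE$ and the restriction functors therefore lift to the $\C^*$-equivariant categories. There they are linear over $\Perf[\mathbb A^1/\C^*]$, through $\Phi$. The graded singularity category of $\Phi^{-1}(0)$ is a functor of this linear category \cite{Pre}. For $X_\theta$ it is $\D(S)$, compatibly with line bundles \cite{Isik}. Now apply Theorem~\ref{thmA}.
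\end{proof}

\begin{example}
Let $S$ be an anticanonical hypersurface in $\prod_a\mathrm{Gr}(k_a,n_a)$. For $i$ in the block $a$, write $n_i=n_a$. Then $\kappa_i=y_i^{n_i}$, where $y_i=(1+x_i)/(1-\sum_jn_jx_j)$. The last condition of Definition~\ref{def disc} says that the limits of the $y_i$ are distinct within each block. So $\Delta$ consists of the $q$ for which
\[ 1+\sum_an_a\,(y_{a,1}+\dots+y_{a,k_a})=0 \]
for some choice of distinct $n_a$-th roots $y_{a,1},\dots,y_{a,k_a}$ of each $q_a$. If some $k_a>1$, then $V$ is not quasi-symmetric. With two or more factors, $\Delta$ is in general not a union of translated subtori. Corollary~\ref{corB} gives an action of the fundamental group of its complement on $\D(S)$.
\end{example}

\begin{example}\label{ex rodland}
Let $G=\mathrm{GL}_2$ and $V=(\C^2)^{\oplus7}\oplus(\det^{-1})^{\oplus7}$, so that $S$ is a linear section of $\mathrm{Gr}(2,7)$. The same computation gives
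\[ \Delta=\{\,-(1+\omega)^{-7}\ :\ \omega^7=1,\ \omega\neq1\,\}. \]
These are the three singular points found in \cite{HT}, up to convention. The fourth point $\omega=1$, which appears for the diagonal torus, is absent.

All three are conifold points. By \eqref{eq real}, the weights that vanish at a vacuum satisfy a positive linear relation. In this example, therefore, none vanishes at a nonzero vacuum. So the nonzero vacua are the solutions of
\[ e^{a(\sigma)}\prod_j\langle Q_j,\sigma\rangle^{Q_j}=e^t, \]
with $a$ restricted to $\ft$. The form $a$ is rational, so $(1,\omega)$ is not isotropic. The implicit function theorem gives one $W$-orbit of vacua near $0$, with $\sigma$ of order $t-t_*$ and value of order $(t-t_*)^2$.

Finally, suppose that a nonzero vacuum at $t_*$ had value $0$. Then the two entries of $a(\sigma)$ would be logarithms of algebraic numbers with a non-real algebraic ratio. This contradicts the Gelfond--Schneider theorem. So the local system extends to a perverse schober on all of $\bT=\C^*$.
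\end{example}

\end{document}
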